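\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{palatino,amsmath,amssymb,amsthm}
\usepackage[colorlinks = true, citecolor = black]{hyperref}

\title[Furstenberg sets without smoothness]{Kaufman's estimate and the Furstenberg set theorem without smoothness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\hh}{\mathbf{h}}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\Hd}{\dim_{\mathrm{H}}}
\newcommand{\Pd}{\dim_{\mathrm{p}}}
\newcommand{\Bd}{\overline{\dim}_{\mathrm{B}}}
\newcommand{\law}{\operatorname{law}}
\newcommand{\dist}{\operatorname{dist}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
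\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\begin{document}

\begin{abstract}
I prove the sharp exceptional set estimate for projections, and the sharp dimension bound for Furstenberg sets, for every family of Lipschitz graphs whose pairwise differences are comparable to affine functions. Both bounds also hold for Lipschitz transversal families, even if the transversality constant at scale $r$ grows like $\log^{\kappa}(1/r)$ with $\kappa < 1/2$. The exponent $1/2$ is the threshold: the Furstenberg bound fails for every $\kappa > 1/2$. As $\kappa \to \infty$, Kaufman's estimate becomes sharp, even for packing dimension.
\end{abstract}

\maketitle

\section{Introduction}

Which property of straight lines makes it possible to improve Kaufman's projection theorem? Let $K \subset \R^{2}$ be a Borel set with $\Hd K \geq t$, let $0 < u \leq \min\{t,1\}$, and write $\pi_{e}(x) = x \cdot e$. Kaufman \cite{Ka} proved in 1968 that
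\begin{equation}\label{kaufman} \Hd \{e \in S^{1} : \Hd \pi_{e}(K) < u\} \leq u. \end{equation}
His argument needs very little: the numbers $\pi_{e}(p)$ and $\pi_{e}(q)$ should separate at speed $|p - q|$ as $e$ varies. Improvements were much harder to find. Bourgain \cite{Bo1,Bo} obtained one for $u$ close to $t/2$, in connection with the Erd\H{o}s--Volkmann ring problem. Orponen \cite{O} gained an $\epsilon$ for $t = 1$ and every $1/2 < u < 1$, with the size of the projections measured by the packing dimension $\Pd$. Orponen and Shmerkin \cite{OS1} did the same for Hausdorff dimension. Finally, building on \cite{OS2}, Ren and Wang \cite{RW} showed that the right hand side of \eqref{kaufman} can be replaced by $\max\{2u - t,0\}$, as conjectured by Oberlin \cite{Ob}. They also solved the Furstenberg set problem of Wolff \cite{Wo}: if $F \subset \R^{2}$ meets every line of a $t$-dimensional family in dimension at least $s > 0$, then
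\begin{equation}\label{furstenberg} \Hd F \geq \min\{s + t, \tfrac{3s + t}{2}, s + 1\}. \end{equation}

The discrete model for these results is the Szemer\'edi--Trotter theorem. That theorem holds for arbitrary \emph{pseudolines}, that is, curves any two of which cross at most once; see \cite{Sz}. The proof of \eqref{furstenberg}, in contrast, passes through sum-product estimates and an orthogonality argument. Orponen, Py\"or\"al\"a and Yi \cite{OPY} extended \eqref{furstenberg} to families of graphs satisfying
\begin{equation}\label{opy} \inf_{\theta} \, (|f(\theta) - g(\theta)| + |f'(\theta) - g'(\theta)|) \gtrsim \|f - g\|_{C^{2}}. \end{equation}
Their proof uses the second derivatives, and it calls on the theorem for straight lines. The earlier extension of Falconer's estimate \cite{Fa} to nonlinear projections, due to Peres and Schlag \cite{PS}, also requires more than one derivative.

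This paper shows that no smoothness is needed, and locates the point at which \eqref{furstenberg} breaks down. Here is the setting. Let $X \subset [0,1)^{2}$ be compact. A \emph{family} is a collection of maps $\pi_{\theta} \colon X \to \R$, $\theta \in [0,1]$, such that the functions $\theta \mapsto \pi_{\theta}(p)$ are $C_{0}$-Lipschitz for some constant $C_{0} \geq 1$. Write
\begin{displaymath} \Gamma_{p} := \{(\theta,\pi_{\theta}(p)) : \theta \in [0,1]\} \quad \text{and} \quad \Delta_{pq}(\theta) := \pi_{\theta}(p) - \pi_{\theta}(q). \end{displaymath}
Logarithms are in base $2$.

\begin{definition}\label{defQ} A family is \emph{quasilinear} if, for all distinct $p,q \in X$, one can write $\Delta_{pq} = w \cdot \ell$, where $\ell$ is affine, $\max_{[0,1]} |\ell| = |p - q|$, and $w$ is a function with values in $[C_{0}^{-1},C_{0}]$. \end{definition}

In other words, the curves $\Gamma_{p}$ are pseudolines, and the distance between two of them is, up to a constant factor, what it would be for two straight lines. This property survives changes of variables $(\theta,y) \mapsto (\theta,h_{\theta}(y))$ which are bi-Lipschitz and increasing in $y$.

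\begin{definition}\label{defT} Let $\kappa \geq 0$ and $\Lambda(r) := C_{0}\log^{\kappa}(4/r)$. A family is \emph{$\kappa$-transversal} if
\begin{displaymath} \frac{|p - q|}{\Lambda(|p - q|)} \leq |\Delta_{pq}(\theta)| + \frac{|\Delta_{pq}(\theta) - \Delta_{pq}(\theta')|}{|\theta - \theta'|} \leq C_{0}|p - q| \end{displaymath}
whenever $p \neq q$ and $0 < |\theta - \theta'| \leq 1/\Lambda(|p - q|)$. \end{definition}

For example, suppose that a bounded subset of $C^{1}[0,1]$ satisfies \eqref{opy} with $C^{1}$ in place of $C^{2}$. Its closure, parametrised by $(f(0),f'(0))$ and rescaled, is $0$-transversal by the mean value theorem. This covers the translates of a convex function with bi-Lipschitz derivative. Here is the main result.

\begin{thm}\label{main} Consider a family which is either quasilinear, or $\kappa$-transversal with $\kappa < 1/2$. Let $K \subset X$ and $\Hd K \geq t > 0$.
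\begin{itemize}
\item[(a)] If $0 < s \leq 1$, and $F \subset \R^{2}$ satisfies $\Hd (F \cap \Gamma_{p}) \geq s$ for all $p \in K$, then
\begin{displaymath} \Hd F \geq \min\{s + t, \tfrac{3s + t}{2}, s + 1\}. \end{displaymath}
\item[(b)] If $K$ is Borel and $0 < u \leq \min\{t,1\}$, then
\begin{displaymath} \Hd \{\theta \in [0,1] : \Hd \pi_{\theta}(K) < u\} \leq \max\{2u - t,0\}. \end{displaymath}
\end{itemize}
\end{thm}

These bounds are already sharp for lines. Theorem \ref{main} contains the dimension bounds of \cite{RW,OPY}, and its proof uses neither of them. In this generality, I do not know of an earlier improvement over Kaufman's bound by any $\epsilon > 0$.

One consequence is a ring theorem in which multiplication plays no role. Let $\phi(a,\theta) = \int_{0}^{a}\int_{0}^{\theta} m$, where $m$ is any measurable function between two positive constants. Then no Borel subgroup $G \subset \R$ with $0 < \Hd G < 1$ satisfies $\phi(G^{2} \cap [0,1]^{2}) \subset G$. Indeed, $\pi_{\theta}(a,b) := b + \phi(a,\theta)$ is $0$-transversal, and (b) applies to $K = G^{2} \cap [0,1/2]^{2}$, with $t = 2\Hd G$ and $u$ slightly larger than $\Hd G$. The case $m \equiv 1$ is due to Edgar and Miller \cite{EM} and Bourgain \cite{Bo1}.

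Logarithmic factors are usually harmless in this subject, and Kaufman's argument works for every $\kappa$. So the restriction $\kappa < 1/2$ may look like a defect of the proof. It is not. Below, $\Bd$ is the upper box dimension.

\begin{thm}\label{counter} Let $\kappa > 1/2$, $0 < s < 1$ and $s + \frac{1 - s}{2\kappa} < u < 1$. There is a $\kappa$-transversal family, with $\Hd X \geq s + u$, which has the following properties.
\begin{itemize}
\item[(a)] Some $F \subset \R^{2}$ satisfies $\Pd F \leq s + u$, and $\Hd (F \cap \Gamma_{p}) \geq s$ for all $p \in X$.
\item[(b)] If $u > s + \frac{1 - s}{\kappa}$, then $\Hd \{\theta : \Bd \pi_{\theta}(X) \leq u\} \geq s$.
\end{itemize}
\end{thm}

Taking $s = 1/2$, one sees that Theorem \ref{main}(a) fails for every $\kappa > 1/2$, and Theorem \ref{main}(b) for every $\kappa > 1$. Moreover, fix $1/2 < u < 1$. For large $\kappa$, one may take $s$ as close to $u$ as desired, while $\Hd X > 1$. Thus, even the $\epsilon$-improvement for packing dimension in \cite{O} fails once transversality is weakened by a large power of a logarithm. I do not settle the endpoint $\kappa = 1/2$, nor part (b) of Theorem \ref{main} for $1/2 \leq \kappa \leq 1$.

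\subsection{Outline of the proof} Pick a random curve $\Gamma_{p}$ and a random point $z$ on it, and consider the scales $\rho^{i}$, $0 \leq i \leq N$. Let $A$ be the set of scales where the point is spread out, given the curve. Let $B$ be the set of scales where the curve is spread out, given the point. The aim is to show that, for most $(i,j) \in A \times B$, the vertical coordinate of $z$ has nearly maximal entropy at scale $\rho^{i + j}$. Mann's theorem on the density of sumsets then gives \eqref{furstenberg}.

By pigeonholing, the configuration looks like a product inside a typical box of length $\rho^{i}$ and angular width $\rho^{j}$, up to an error of about $N^{-1/2}$. In such a box one can travel along a curve, switch to another curve, travel back, and switch again. This loop almost preserves the measure, yet it moves the point vertically, always in the same direction, by about $\rho^{i + j}$. That forces the vertical distribution to be almost uniform at slightly larger scales (Section \ref{secProduct}). A loss of $N^{\kappa}$ in transversality shortens the displacement, and the argument survives while $N^{\kappa - 1/2}$ is small. Section \ref{secGeneral} adds up the entropy found in the different boxes, and Section \ref{secCounter} contains the examples.

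Several ideas have precedents. The distinction between uniform and atomic scales comes from the work of Bourgain \cite{Bo1} and Hochman \cite{Ho}. Obtaining invariance from a commutator is the high entropy method of Einsiedler and Katok \cite{EK}. Anisotropic boxes of point-line pairs were studied by Cohen, Pohoata and Zakharov \cite{CPZ}. For linear projections, Orponen and Shmerkin \cite{OS3}, and Cohen, Shmerkin, Wang and Zakharov \cite{CSWZ}, recently proved that directions spread out at almost all scales cause no loss of dimension. This corresponds to the case where $A$ contains almost every scale.

\section{Preliminaries and a reduction}\label{secPrelim}

Until Section \ref{secCounter}, fix a family as in Theorem \ref{main}, and put $\kappa := 0$ in the quasilinear case. I use the parameters
\begin{displaymath} \rho := 2^{-R}, \qquad \delta := \rho^{N}, \qquad L := \lceil \log^{2} N \rceil, \end{displaymath}
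where $R$ is a large integer and $N$ is much larger. Constants in $\lesssim$ and $O(\cdot)$ may depend on the family and on the dimension parameters. They do not depend on $N$, and they depend on $R$ only when this is indicated. The notation $o(\cdot)$ refers to $N \to \infty$ with $R$ fixed. Note that $2^{-L}$ is smaller than any negative power of $N$.

For $y \in \R$ and $m \in \Z$, let $[y]_{m} := \lfloor \rho^{-m}y \rfloor$. For $\theta \in [0,1)$, let $\theta_{i} := \rho^{i}[\theta]_{i}$. For $p \in X$, let $p_{j}$ be the half-open dyadic square of side $\rho^{j}$ containing $p$.

\subsection{Slopes} The next lemma is a substitute for the slope of a line.

\begin{lemma}\label{slopes} There is a constant $C \geq 1$ such that the following holds with $\Lambda := C\log^{\kappa}(4/\delta)$. For distinct $a,a' \in [0,1]$ there is a $C$-Lipschitz function $\psi = \psi_{a,a'} \colon X \to \R$ such that, for all $p,q \in X$,
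\begin{equation}\label{S1} \Delta_{pq}(a) = c \cdot (\psi(p) - \psi(q))(a - a') + O(|\Delta_{pq}(a')|) \end{equation}
for some $c = c(p,q,a,a') \in [C^{-1},C]$. If $|a - a'| \leq 1/\Lambda$ and $|p - q| \geq \delta$, then
\begin{equation}\label{S2} |p - q| \leq \Lambda \, (|\Delta_{pq}(a')| + |\psi(p) - \psi(q)|). \end{equation}
\end{lemma}

\begin{proof} In the transversal case, take $\psi := (\pi_{a} - \pi_{a'})/(a - a')$ and $c = 1$. The Lipschitz bound follows by splitting the interval between $a$ and $a'$ into short pieces, and \eqref{S2} is part of Definition \ref{defT}.

In the quasilinear case, take $\psi := \pi_{1} - \pi_{0}$. Write $\Delta_{pq} = w\ell$ with $\ell(\theta) = \ell(a') + m(\theta - a')$. Then
\begin{displaymath} \psi(p) - \psi(q) = m\bar{w} + (w(1) - w(0))\ell(a') = m\bar{w} + O(|\Delta_{pq}(a')|), \end{displaymath}
where $\bar{w} = (1 - a')w(1) + a'w(0) \in [C_{0}^{-1},C_{0}]$. This gives \eqref{S1} with $c = w(a)/\bar{w}$. It also gives \eqref{S2}, since $|p - q| \leq |\ell(a')| + |m|$. \end{proof}

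Note that $\Lambda \lesssim_{R} N^{\kappa}$. By \eqref{S1},
\begin{equation}\label{upper} |\Delta_{pq}(a)| \lesssim |\Delta_{pq}(a')| + |p - q||a - a'|, \qquad a,a' \in [0,1]. \end{equation}
Next, fix $\theta$, and let $Y$ be a set of points which lie in one square of side $\rho^{j}$ and have the same value of $[\pi_{\theta}(p)]_{N}$. Then, for $0 \leq l \leq N - j$,
\begin{equation}\label{fibre} Y \text{ meets } O(\Lambda^{2}\rho^{-l}) \text{ dyadic squares of side } \rho^{j + l}. \end{equation}
Indeed, by \eqref{S2} with $a' = \theta$ and any nearby $a$, the function $\psi$ maps a $2\Lambda\rho^{j + l}$-separated subset of $Y$ injectively to a $\rho^{j + l}$-separated subset of an interval of length $O(\rho^{j})$.

\begin{definition} A set $Y \subset \R^{d}$, $d \in \{1,2\}$, is \emph{$j$-thin} if, for each $1 \leq l \leq L$, it meets at most $36\rho^{1 - l}$ dyadic cubes of side $\rho^{j + l}$. \end{definition}

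For instance, an interval of length $2\rho^{j + 1}$ is $j$-thin.

\subsection{Information} All random variables below take finitely many values. Let $\hh(Y \mid Z)$ be the random variable which equals $-\log \PP(Y = y \mid Z = z)$ on the event $\{Y = y, Z = z\}$, and let
\begin{displaymath} \ii(Y;Y' \mid Z) := \hh(Y \mid Z) - \hh(Y \mid Y',Z). \end{displaymath}
Their expectations are the entropy $H(Y \mid Z)$ and the mutual information $I(Y;Y' \mid Z)$. The chain rule for $\hh$ holds pointwise. I also use these elementary facts.
\begin{itemize}
\item[(H1)] Suppose that, on an event $\Omega$, the variable $Y$ takes at most $M$ values for each value of $Z$. Then $\PP(\Omega \cap \{\hh(Y \mid Z) \geq v\}) \leq M2^{-v}$.
\item[(H2)] Since $\E 2^{-\ii} \leq 1$, one has $\PP(\ii \leq -v) \leq 2^{-v}$. In particular, the negative part of $\ii$ has expectation at most $2$.
\item[(H3)] $|\hh(Y) - \hh(Y')| \leq \hh(Y \mid Y') + \hh(Y' \mid Y)$.
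\item[(H4)] Pinsker's inequality: $\|\law(Y,Y') - \law(Y) \times \law(Y')\|_{1} \leq 2\sqrt{I(Y;Y')}$.
\end{itemize}

\subsection{Sumsets} Two results from additive combinatorics are needed. The first is the finite form of Mann's theorem \cite{Mann}; see also \cite[Chapter I]{HR}.

\begin{thm}[Mann]\label{mann} Let $A,B \subset \{0,1,2,\ldots\}$ both contain $0$, and let $0 < \gamma \leq 1$. If $|A \cap [1,m]| + |B \cap [1,m]| \geq \gamma m$ for $m = 1,\ldots,n$, then $|(A + B) \cap [1,n]| \geq \gamma n$. \end{thm}

The second is the arithmetic removal lemma of Green \cite[Theorem 1.5]{Gr}.

\begin{thm}[Green]\label{green} For every $\epsilon > 0$ there is $\epsilon' > 0$ such that the following holds. Let $A_{1},A_{2},A_{3}$ be subsets of an abelian group of order $n$, and suppose that $a_{1} + a_{2} = a_{3}$ has at most $\epsilon' n^{2}$ solutions with $a_{i} \in A_{i}$. Then all solutions can be destroyed by removing at most $\epsilon n$ elements from each $A_{i}$. \end{thm}

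They will be used in the following combination.

\begin{lemma}\label{robust} For all $s,b,\epsilon > 0$ there is $\epsilon' > 0$ such that the following holds for integers $0 \leq n \leq N$, $N \geq 1$. Let $A,B \subset \{0,\ldots,N\}$ satisfy
\begin{displaymath} |A \cap [0,m)| \geq sm - \epsilon' N \quad \text{and} \quad |B \cap [0,m)| \geq bm - \epsilon' N, \qquad m = 0,\ldots,n. \end{displaymath}
Let $D \subset \Z$, and assume that at most $\epsilon' N^{2}$ pairs $(i,j) \in A \times B$ have $i + j \leq n$ and $i + j \notin D$. Then $|D + \{0,1,2\}| \geq \min\{1,s + b\}n - \epsilon N$. \end{lemma}

\begin{proof} Let $0 < \zeta < \min\{s,b\}$ be small in terms of $\epsilon$, and let $\epsilon' \leq \zeta^{2}$ be small enough. Apply Theorem \ref{green} in $\Z/3N\Z$ to $A$, $B$ and $\{0,\ldots,n\} \setminus D$. This gives sets $A' \subset A$, $B' \subset B$ and $D' \supset D$, each differing from the original by at most $\zeta^{2}N$ elements, such that $(A' + B') \cap [0,n] \subset D'$.

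Let $m_{1} \in \{0,\ldots,n\}$ minimise $|A' \cap [0,m)| - (s - \zeta)m$. This quantity vanishes at $0$ and is at least $\zeta m - 2\zeta^{2}N$, so $m_{1} \leq 2\zeta N$. By minimality,
\begin{displaymath} |A' \cap [m_{1},m_{1} + m)| \geq (s - \zeta)m, \qquad 0 \leq m \leq n - m_{1}. \end{displaymath}
Choose $m_{2}$ in the same way for $B'$. One may assume that $n' := n - m_{1} - m_{2} \geq 1$, since otherwise the claim is trivial. Then $m_{1} \in A'$ and $m_{2} \in B'$. Let
\begin{displaymath} \tilde{A} := \{0\} \cup \{i - m_{1} + 1 : i \in A', \ i \geq m_{1}\}, \end{displaymath}
and define $\tilde{B}$ similarly. By Theorem \ref{mann},
\begin{displaymath} |(\tilde{A} + \tilde{B}) \cap [1,n']| \geq \min\{1,s + b - 2\zeta\}n'. \end{displaymath}
The set on the left is contained in $D' + \{0,1,2\} - m_{1} - m_{2}$, and the lemma follows. \end{proof}

\subsection{A discretised statement} Theorem \ref{main} is a consequence of the following estimate, in which $\delta$ is any dyadic scale.

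\begin{thm}\label{entropy} Let $0 < s \leq 1$ and $0 < t \leq 2$, and let $\delta \to 0$ along a sequence in $2^{-\N}$. For each $\delta$, let $(p,\theta)$ be a random pair with finitely many values in $X \times (\delta\Z \cap [0,1))$. Assume that, uniformly in $x$, $x'$, $p$ and $r \geq \delta$,
\begin{displaymath} \PP(p \in B(x,r)) \leq \delta^{-o(1)}r^{t} \quad \text{and} \quad \PP(\theta \in B(x',r) \mid p) \leq \delta^{-o(1)}r^{s}. \end{displaymath}
Let $z := (\theta,\lfloor \pi_{\theta}(p)/\delta \rfloor)$ and $\gamma(s,t) := \min\{t,\frac{s + t}{2},1\}$. Then
\begin{displaymath} I(p;z) \geq (\gamma(s,t) - o(1))\log(1/\delta). \end{displaymath}
\end{thm}

\begin{proof}[Proof of Theorem \ref{main}, assuming Theorem \ref{entropy}] I use the discrete Frostman lemma \cite[Proposition A.1]{FO}. It says that any set $Y \subset [0,1]^{d}$ with $\calH^{s}_{\infty}(Y) \geq c > 0$ contains a $\delta$-separated set whose normalised counting measure gives mass $O(r^{s}/c)$ to each ball of radius $r \geq \delta$.

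(a) Let $E_{p} := \{\theta \in [0,1) : (\theta,\pi_{\theta}(p)) \in F\}$. Since the curves are Lipschitz graphs, $\Hd E_{p} \geq s$. Decrease $s$ and $t$ slightly, and pass to a subset of $K$, so that $\calH^{t}_{\infty}(K) \geq c$ and $\calH^{s}_{\infty}(E_{p}) \geq c$ for all $p \in K$, with some $c > 0$.

Let $v > \Hd F$ and $n_{0} \geq 2$. Cover $F$ by sets $F_{n}$, $n \geq n_{0}$, where $F_{n}$ is a union of at most $2^{nv}$ squares of side $2^{-n}$. By the subadditivity of Hausdorff content, used twice, there is $n \geq n_{0}$ such that the points $p \in K$ with
\begin{displaymath} \calH^{s}_{\infty}(\{\theta \in E_{p} : (\theta,\pi_{\theta}(p)) \in F_{n}\}) \geq cn^{-2} \end{displaymath}
form a set of $t$-dimensional content at least $cn^{-2}$. Put $\delta = 2^{-n}$. Choose first $p$ and then $\theta$ at random, using the discrete Frostman lemma in these sets, and round $\theta$ down to $\delta\Z$. Then $z$ takes $O(2^{nv})$ values. As $n_{0} \to \infty$, Theorem \ref{entropy} gives
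\begin{displaymath} nv + O(1) \geq H(z) = H(\theta \mid p) + I(p;z) \geq (s + \gamma(s,t) - o(1))n. \end{displaymath}
Hence $v \geq s + \gamma(s,t)$.

(b) Suppose that the claim fails. Then there are $u' < u$ and $s > \max\{2u - t,0\}$ such that
\begin{displaymath} E := \{\theta \in [0,1) : \Hd \pi_{\theta}(K) < u'\} \end{displaymath}
has $\calH^{s}_{\infty}(E) > 0$. Note that $u' < \gamma(s,t)$. Decrease $t$ slightly, keeping this inequality, so that $K$ carries a probability measure $\mu$ with $\mu(B(x,r)) \lesssim r^{t}$.

Pigeonholing as in (a), one finds arbitrarily large $n$, and a subset of $E$ of content at least $n^{-2}$, with the following property. For each $\theta$ in the subset, there is $K_{\theta} \subset K$ with $\mu(K_{\theta}) \geq n^{-2}$ such that $\pi_{\theta}(K_{\theta})$ is covered by $2^{nu'}$ intervals of length $\delta = 2^{-n}$. Let $\nu$ be given by the discrete Frostman lemma in this subset. Round the points $\theta$ down to $\delta\Z$, and move the $\mu$-mass of each $\delta$-square to one point of $K$ in that square. Modify the sets $K_{\theta}$ accordingly. This only multiplies the number of intervals by a constant.

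Let $G := \{(p,\theta) : p \in K_{\theta}\}$, and delete from $G$ the fibres over those $p$ for which the fibre has $\nu$-measure less than $n^{-2}/2$. Then $(\mu \times \nu)(G) \geq n^{-2}/2$. Let $(p,\theta)$ have the law of $\mu \times \nu$ conditioned on $G$. This pair satisfies the hypotheses of Theorem \ref{entropy}. Its law has density at most $2n^{2}$ with respect to a product of probability measures, so $I(p;\theta) \leq \log(2n^{2})$. Therefore
\begin{displaymath} I(p;z) = I(p;\theta) + H(z \mid \theta) \leq u'n + O(\log n), \end{displaymath}
which contradicts Theorem \ref{entropy}. \end{proof}

\section{Product-like configurations}\label{secProduct}

This section treats a configuration inside a single box. If the configuration is spread out in both variables, and is close to a product in the sense that $\calI$ below is small, then its vertical distribution is almost uniform at three consecutive scales.

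\begin{proposition}\label{product} Let $i \geq 4L$, $j \geq 0$ and $k := i + j \leq N - 4L$. Let $(p,\theta)$ be a random pair such that $a_{0} := \theta_{i}$ and $p_{j}$ are constant, and the values of $\pi_{a_{0}}(p)$ lie in an interval of length $\rho^{k - L}$. Assume that
\begin{equation}\label{spread} \PP(\theta \in Y) \leq 1 - R^{-2} \quad \text{and} \quad \PP(p \in Y') \leq 1 - R^{-2} \end{equation}
for all $i$-thin sets $Y \subset \R$ and all $j$-thin sets $Y' \subset \R^{2}$. Write $\xi := \theta_{i + 3L}$ and $\eta := p_{j + 3L}$. Let $U,V$ be functions of $(p,\theta)$ such that
\begin{itemize}
\item $U$ determines $\eta$, and determines $\pi_{a_{0}}(p)$ up to an error of $\rho^{k + 2L}$;
\item $V$ determines $\xi$, and determines $\pi_{\xi}(p)$ up to an error of $\rho^{k + 2L}$.
\end{itemize}
Put $\calI := I(\xi;U) + I(\eta;V)$ and $y := \pi_{\xi}(p) + \sigma$, where $\sigma \in \R$ is arbitrary. Then, for $m \in \{k - 4,k - 3,k - 2\}$,
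\begin{equation}\label{productEq} \PP\big(\hh([y]_{m + 1} \mid [y]_{m},\xi,\eta) < R - C_{1}\big) \lesssim_{R} \Lambda\sqrt{\calI}. \end{equation}
The constant $C_{1}$ depends only on the family.
\end{proposition}

The proof starts with a lemma, which is where the ordering of $\R$ enters. A distribution which is preserved by a steady drift to the right must be locally almost uniform.

\begin{lemma}\label{drift} Let $Y,Y'$ be real random variables with the same law. Let $M \geq 1$ and $0 < Mr \leq \rho^{m + 1}$, and assume that $\PP(r \leq Y' - Y \leq Mr) \geq 1 - \epsilon$. Then
\begin{displaymath} \PP\big(\hh([Y]_{m + 1} \mid [Y]_{m}) < R - \log(8M)\big) \leq 10\epsilon\rho^{m}/r. \end{displaymath}
\end{lemma}

\begin{proof} Let $\lambda$ be the common law, let $\Omega := \{r \leq Y' - Y \leq Mr\}$, and define the flux $\Phi(x) := \PP(\Omega, \ Y < x \leq Y')$. Since the two laws agree,
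\begin{displaymath} \Phi(x) = \PP(\Omega, \ Y < x) - \PP(\Omega, \ Y' < x) = \PP(\Omega^{c}, \ Y' < x) - \PP(\Omega^{c}, \ Y < x). \end{displaymath}
So $\Phi$ has total variation at most $2\epsilon$. Also,
\begin{equation}\label{flux} \PP(\Omega, \ Y \in [x - r,x)) \leq \Phi(x) \leq \lambda([x - Mr,x)). \end{equation}

Let $J$ be a dyadic interval of length $\rho^{m}$. Let $\Phi_{J}$ and $v_{J}$ be the infimum and the oscillation of $\Phi$ on the closure of $J$. The second inequality in \eqref{flux} gives $\lambda(J) \geq \rho^{m}\Phi_{J}/(2Mr)$. If $J' \subset J$ is a dyadic interval of length $\rho^{m + 1}$, the first inequality gives $\PP(\Omega, \ Y \in J') \leq 2\rho^{m + 1}(\Phi_{J} + v_{J})/r$. Hence
\begin{displaymath} \lambda(J') \leq 4M\rho\lambda(J) + \big(2\rho^{m + 1}v_{J}/r + \PP(\Omega^{c}, \ Y \in J')\big). \end{displaymath}
Summed over all $J$ and $J'$, the terms in brackets add up to at most $5\epsilon\rho^{m}/r$. So the intervals $J'$ with $\lambda(J') > 8M\rho\lambda(J)$ have total mass at most $10\epsilon\rho^{m}/r$. \end{proof}

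\begin{proof}[Proof of Proposition \ref{product}] Denote the values of $\xi$ by $a,a'$, and the values of $\eta$ by $Q,Q'$. Let $\alpha$, $\beta$ and $\mu$ be the laws of $\xi$, $\eta$ and $(\xi,\eta)$. If $\mu(a,Q) > 0$, let $\PP_{a,Q}$ be the law of $(p,\theta)$ given $(\xi,\eta) = (a,Q)$, and set
\begin{align*} d(a,Q) := {} & \|\law(U \mid \xi = a,\eta = Q) - \law(U \mid \eta = Q)\|_{1}\\ & + \|\law(V \mid \xi = a,\eta = Q) - \law(V \mid \xi = a)\|_{1}. \end{align*}
If $\mu(a,Q) = 0$, set $d(a,Q) := 4$. Since $U$ determines $\eta$ and $V$ determines $\xi$, (H4) and the triangle inequality give
\begin{equation}\label{pinsker} \|\mu - \alpha \times \beta\|_{1} + \sum_{a,Q} \alpha(a)\beta(Q)d(a,Q) \lesssim \sqrt{\calI}. \end{equation}

Let $S$ be the set of values of $p$, and fix a point $q_{Q} \in S \cap Q$ for each $Q$. Say that $(a',Q')$ is \emph{opposite} to $(a,Q)$ if
\begin{displaymath} |a - a'| \geq \rho^{i + 1} \quad \text{and} \quad |\psi(q_{Q'}) - \psi(q_{Q})| \geq \rho^{j + 1}/\Lambda, \quad \text{where } \psi = \psi_{a,a'}. \end{displaymath}
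I claim that the pairs opposite to any given $(a,Q)$ have $(\alpha \times \beta)$-measure at least $R^{-4}$. By \eqref{spread}, the first condition holds for a set of $a'$ of $\alpha$-measure at least $R^{-2}$. Fix such an $a'$, and consider
\begin{displaymath} Y' := \{q \in S : |\psi(q) - \psi(q_{Q})| \leq 2\rho^{j + 1}/\Lambda\}. \end{displaymath}
For $q,q' \in S$, \eqref{upper} gives $|\Delta_{qq'}(a')| \lesssim \rho^{k - L} \leq \rho^{j + 3L}$. Also $|a - a'| \leq \rho^{4L} \leq 1/\Lambda$. So, if $1 \leq l \leq L$ and $|q - q'| \geq \rho^{j + l}$, then \eqref{S2} implies
\begin{displaymath} |\psi(q) - \psi(q')| \geq \rho^{j + l}/(2\Lambda). \end{displaymath}
It follows that a $\rho^{j + l}$-separated subset of $Y'$ has at most $9\rho^{1 - l}$ points. Splitting the dyadic squares into four parity classes, one sees that $Y'$ is $j$-thin. Thus $\PP(p \notin Y') \geq R^{-2}$. Since $\psi$ varies by $O(\rho^{j + 3L})$ on each $Q'$, every $Q'$ which meets $S \setminus Y'$ satisfies the second condition. This proves the claim.

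Let $\epsilon(a,Q)$ be the minimum of
\begin{displaymath} d(a,Q) + d(a',Q) + d(a',Q') + d(a,Q') \end{displaymath}
over the pairs $(a',Q')$ opposite to $(a,Q)$. By the claim and \eqref{pinsker},
\begin{equation}\label{epsAverage} \sum_{a,Q} \alpha(a)\beta(Q)\epsilon(a,Q) \lesssim R^{4}\sqrt{\calI}. \end{equation}

Fix $(a,Q)$ with $\epsilon := \epsilon(a,Q) < 1$, and let $(a',Q')$ attain the minimum. Then all four pairs have positive $\mu$-measure. By gluing together four maximal couplings, construct random pairs $\omega_{1},\ldots,\omega_{5}$ whose laws are, in this order,
\begin{displaymath} \PP_{a,Q}, \qquad \PP_{a',Q}, \qquad \PP_{a',Q'}, \qquad \PP_{a,Q'}, \qquad \PP_{a,Q}, \end{displaymath}
and which, with probability at least $1 - \epsilon$, satisfy
\begin{displaymath} U(\omega_{1}) = U(\omega_{2}), \quad V(\omega_{2}) = V(\omega_{3}), \quad U(\omega_{3}) = U(\omega_{4}), \quad V(\omega_{4}) = V(\omega_{5}). \end{displaymath}
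Assume that these four equalities hold, and let $p^{n}$ be the first coordinate of $\omega_{n}$. The equalities for $V$ give
\begin{displaymath} |\Delta_{p^{3}p^{2}}(a')| + |\Delta_{p^{5}p^{4}}(a)| \lesssim \rho^{k + 2L}. \end{displaymath}
The equalities for $U$ give, by \eqref{upper} and $|a - a_{0}| \leq \rho^{i}$,
\begin{displaymath} |\Delta_{p^{2}p^{1}}(a)| + |\Delta_{p^{4}p^{3}}(a)| \lesssim \rho^{k + 2L}. \end{displaymath}
Put $\tau := (\psi(q_{Q'}) - \psi(q_{Q}))(a - a')$. This number is not random, and $\rho^{k + 2}/\Lambda \leq |\tau| \lesssim \rho^{k}$. Since $p^{2} \in Q$ and $p^{3} \in Q'$, \eqref{S1} now shows that
\begin{displaymath} \pi_{a}(p^{5}) - \pi_{a}(p^{1}) = \Delta_{p^{3}p^{2}}(a) + O(\rho^{k + 2L}) = c\tau + O(\rho^{k + 2L}), \qquad c \in [C^{-1},C]. \end{displaymath}
The error is $o(|\tau|)$. So the left hand side, divided by $\tau$, lies in $[1/(2C),2C]$.

The variables $\pi_{a}(p^{1}) + \sigma$ and $\pi_{a}(p^{5}) + \sigma$ both have the law of $y$ under $\PP_{a,Q}$. Apply Lemma \ref{drift} to them, in the order dictated by the sign of $\tau$, with $r = |\tau|/(2C)$ and $M = 4C^{2}$. For large $R$ one has $Mr \leq \rho^{k - 1} \leq \rho^{m + 1}$, and $\rho^{m}/r \lesssim \rho^{-6}\Lambda$. Hence, with $C_{1} := \log(32C^{2})$, the event in \eqref{productEq} has $\PP_{a,Q}$-probability $\lesssim_{R} \Lambda\epsilon(a,Q)$. This bound is trivial if $\epsilon(a,Q) \geq 1$. Averaging with respect to $\mu$, and using \eqref{pinsker} and \eqref{epsAverage}, gives \eqref{productEq}. \end{proof}

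\section{General configurations}\label{secGeneral}

In this section I prove Theorem \ref{entropy}. Once $R$ is fixed, one may assume that $\delta = \rho^{N}$. Indeed, decreasing $\delta$ to the next such scale preserves the hypotheses, and changes $I(p;z)$ by at most $R$. Thus $\theta = \theta_{N}$ and $z = (\theta,[\pi_{\theta}(p)]_{N})$. Most of the work goes into the following proposition.

\begin{proposition}\label{core} Let $s,b,\epsilon > 0$, and let $R$ be large in terms of these numbers and the family. Let $j_{0} = j_{0}(N) \in \{0,\ldots,N\}$. Assume that, with probability $1 - o(1)$, all the following inequalities hold:
\begin{align} \hh(\theta_{i} \mid p) & \geq sRi - o(N), & 0 \leq i \leq N, \label{hypA}\\ \hh(p_{j} \mid z,p_{j_{0}}) & \geq bR(j - j_{0}) - o(N), & j_{0} \leq j \leq N. \label{hypB} \end{align}
Then, for all large $N$,
\begin{displaymath} I(p;z \mid p_{j_{0}}) \geq \min\{1,s + b\}R(N - j_{0}) - \epsilon RN. \end{displaymath}
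\end{proposition}

\subsection{Choosing the scale $j_{0}$} I first deduce Theorem \ref{entropy} from Proposition \ref{core}. Fix $0 < \gamma < \gamma(s,t)$ and $\epsilon > 0$, and put $b := t - \gamma$. Then $b > 0$ and $\min\{1,s + b\} > \gamma$. Let $J \in \{0,\ldots,N\}$ be the first index which minimises $\hh(p_{j} \mid z) - bRj$.

The hypotheses of Theorem \ref{entropy} give \eqref{hypA}, and also $\hh(p_{j}) \geq tRj - o(N)$ for all $j$. On the event $\{J = j_{0}\}$, minimality gives \eqref{hypB}. Since $p_{0}$ is constant, it also gives $\hh(p_{j_{0}} \mid z) \leq bRj_{0}$, whence
\begin{equation}\label{hypC} \hh(p_{j_{0}}) - \hh(p_{j_{0}} \mid z) \geq \gamma Rj_{0} - o(N). \end{equation}

Fix any $j_{0}$ with $\PP(J = j_{0}) \geq N^{-2}$, and mark with a prime the quantities computed conditionally on $J = j_{0}$. For any variable $Y$, one has
\begin{displaymath} \hh'(Y) \geq \hh(Y) - 2\log N \quad \text{and} \quad \PP'(\hh'(Y) \geq \hh(Y) + 2\log N) \leq N^{-2}. \end{displaymath}
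Only $O(N)$ variables are involved in \eqref{hypA}, \eqref{hypB} and \eqref{hypC}. So these inequalities hold for $\hh'$ with $\PP'$-probability $1 - o(1)$. By \eqref{hypC} and (H2), $I'(p_{j_{0}};z) \geq \gamma Rj_{0} - o(N)$. Proposition \ref{core} now yields
\begin{displaymath} I'(p;z) = I'(p_{j_{0}};z) + I'(p;z \mid p_{j_{0}}) \geq (\gamma - 2\epsilon)RN \end{displaymath}
for large $N$, uniformly in $j_{0}$. The excluded values of $j_{0}$ have total probability $o(1)$, and $I(p;z) \geq I(p;z \mid J) - \log(N + 1)$. Hence $I(p;z) \geq (\gamma - 3\epsilon)RN$, which proves Theorem \ref{entropy}.

The rest of this section contains the proof of Proposition \ref{core}.

\subsection{The sets $A$ and $B$} Define two random sets of scales.
\begin{itemize}
\item An index $0 \leq i < N$ belongs to $A$ if the conditional law of $\theta$, given $(p,\theta_{i})$, assigns mass at most $1 - 1/R$ to every $i$-thin set.
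\item An index $j_{0} \leq j < N$ belongs to $B$ if the conditional law of $p$, given $(z,p_{j})$, assigns mass at most $1 - 1/R$ to every $j$-thin set.
\end{itemize}

\begin{lemma}\label{density} With probability $1 - O(R^{-1/2})$, for all $0 \leq i \leq N$ and $j_{0} \leq j \leq N$,
\begin{displaymath} |A \cap [0,i)| \geq si - O(R^{-1/2}N) \quad \text{and} \quad |B \cap [j_{0},j)| \geq b(j - j_{0}) - O(R^{-1/2}N). \end{displaymath}
\end{lemma}

\begin{proof} Consider $B$ first. Write $e_{j} := \hh(p_{j} \mid z,p_{j_{0}})$ and
\begin{displaymath} \bar{e}_{j} := \max_{j \leq n \leq N} \big(e_{n} - (R + 1)(n - j)\big) \geq e_{j}. \end{displaymath}
Then $\bar{e}_{j + 1} - \bar{e}_{j} \leq \min\{R + 1,T_{j}\}$, where
\begin{displaymath} T_{j} := \bar{e}_{j + 1} - e_{j} = \max_{1 \leq l \leq N - j} \big(\hh(p_{j + l} \mid z,p_{j}) - (R + 1)(l - 1)\big). \end{displaymath}
On the event $\{j \notin B\}$, there is a $j$-thin set $Y = Y(z,p_{j})$ of conditional probability more than $1 - 1/R$. In particular $\PP(j \notin B, \ p \notin Y) \leq 1/R$. Apply (H1), counting squares by thinness for $l \leq L$ and by \eqref{fibre} for $l > L$. This gives
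\begin{displaymath} \PP(j \notin B, \ p \in Y, \ T_{j} \geq v) \lesssim 2^{-v}\Big(\sum_{l \leq L} 2^{-l} + \Lambda^{2}2^{R}\sum_{l > L} 2^{-l}\Big) \lesssim 2^{-v}. \end{displaymath}
Therefore $\E[(\bar{e}_{j + 1} - \bar{e}_{j})_{+}\mathbf{1}_{\{j \notin B\}}] \lesssim 1$. Similarly, \eqref{fibre} gives $\PP(\bar{e}_{j_{0}} \geq v) \lesssim \Lambda^{2}2^{-v}$, so $\E \bar{e}_{j_{0}} = o(N)$. Summing the increments,
\begin{displaymath} e_{j} \leq \bar{e}_{j} \leq (R + 1)|B \cap [j_{0},j)| + Z, \qquad j_{0} \leq j \leq N, \end{displaymath}
where $Z \geq 0$ does not depend on $j$, and $\E Z \lesssim N$. With probability $1 - O(R^{-1/2})$ one has $Z \leq R^{1/2}N$, and the claim follows from \eqref{hypB}.

For $A$, repeat the argument with $e_{i} := \hh(\theta_{i} \mid p)$, starting from $i = 0$. Use \eqref{hypA}, and replace \eqref{fibre} by the trivial count $\rho^{-l}$. \end{proof}

\subsection{Finding product-like boxes} Put $y^{i} := \pi_{\theta_{i}}(p) + \sigma$, where $\sigma$ is a constant to be chosen in a moment, and define
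\begin{displaymath} W_{i,j} := \big(\theta_{i}, \ p_{j}, \ ([y^{n}]_{n + j - L})_{0 \leq n \leq i}\big). \end{displaymath}
If $i \leq i'$ and $j \leq j'$, then $W_{i',j'}$ determines $W_{i,j}$. Also, $W_{i,j}$ is a function of $(p,\theta_{i})$. I claim that $\sigma$ can be chosen so that, uniformly for $i + j \leq N$,
\begin{equation}\label{almost} W_{i,j} \text{ agrees with a function of } (z,p_{j}) \text{ with probability } 1 - o(1). \end{equation}
Consider the event that $\dist(y^{n},\rho^{n + j - L}\Z) \leq \rho^{n + j - 1}$ for some $n,j \geq 0$ with $n + j \leq N$. Its probability, averaged over $\sigma \in [0,\rho^{-L}]$, is $O(N^{2}\rho^{L - 1}) = o(1)$. Fix $\sigma$ for which the probability is $o(1)$. By \eqref{upper}, two outcomes with the same $(z,p_{j})$ give values of $y^{n}$ which differ by $O(\delta + \rho^{n + j}) \leq \rho^{n + j - 1}$. So, outside the event above, $W_{i,j}$ equals its value at one fixed outcome with the same $(z,p_{j})$. This proves \eqref{almost}.

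For $0 \leq i \leq N$ and $0 \leq m < N$, define
\begin{displaymath} j(i,m) := \max\{j_{0},m + 1 - i\} \quad \text{and} \quad g(i,m) := \hh\big([y^{i}]_{m + 1} \mid [y^{i}]_{m},\theta_{i},p_{j(i,m)}\big). \end{displaymath}
Thus $g(i,m)$ is the information in one digit of the vertical coordinate, as seen from horizontal scale $\rho^{i}$. Let
\begin{displaymath} \calP := \{(i,j) : i \geq 4L, \ j \geq j_{0}, \ i + j \leq N - 4L\}. \end{displaymath}

\begin{lemma}\label{local} One has
\begin{displaymath} \sum_{(i,j) \in \calP} \ \sum_{m = i + j - 4}^{i + j - 2} \PP\big(i \in A, \ j \in B, \ g(i + 3L,m) < R - R^{1/2}\big) \lesssim \frac{N^{2}}{R}. \end{displaymath}
\end{lemma}

\begin{proof} Fix $(i,j) \in \calP$, and write $W = W_{i,j}$, $\xi = \theta_{i + 3L}$ and $\eta = p_{j + 3L}$. Call a value of $W$ \emph{spread} if the conditional law of $(p,\theta)$ satisfies \eqref{spread}. I first show that
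\begin{equation}\label{notSpread} \PP(i \in A, \ j \in B, \ W \text{ is not spread}) \leq 2/R + o(1). \end{equation}
Let $\mathcal{W}$ be the set of values $w$ of $W$ for which some $j$-thin set $Y(w)$ satisfies $\PP(p \notin Y(w) \mid W = w) < R^{-2}$. Let $\tilde{W}$ be the function of $(z,p_{j})$ from \eqref{almost}. The event $\{j \in B, \ \tilde{W} \in \mathcal{W}\}$ is determined by $(z,p_{j})$. So, by the definition of $B$,
\begin{displaymath} \frac{1}{R}\PP(j \in B, \ \tilde{W} \in \mathcal{W}) \leq \PP(\tilde{W} \in \mathcal{W}, \ p \notin Y(\tilde{W})) \leq R^{-2} + o(1). \end{displaymath}
Hence $\PP(j \in B, \ W \in \mathcal{W}) \leq 1/R + o(1)$. The same argument applies to $A$, because $W$ is a function of $(p,\theta_{i})$. This proves \eqref{notSpread}.

Conditionally on a spread value of $W$, Proposition \ref{product} applies with
\begin{displaymath} U := W_{i,j + 3L} \quad \text{and} \quad V := W_{i + 3L,j}. \end{displaymath}
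Indeed, with $k = i + j$, the variables $W$, $U$ and $V$ contain $[y^{i}]_{k - L}$, $[y^{i}]_{k + 2L}$ and $[y^{i + 3L}]_{k + 2L}$, respectively. Put $y = y^{i + 3L}$ and
\begin{displaymath} \calI_{i,j} := I(\xi;U \mid W) + I(\eta;V \mid W). \end{displaymath}
Averaging over $W$ and using Jensen's inequality, for $k - 4 \leq m \leq k - 2$,
\begin{displaymath} \PP\big(W \text{ is spread}, \ \hh([y]_{m + 1} \mid [y]_{m},W,\xi,\eta) < R - C_{1}\big) \lesssim_{R} \Lambda\sqrt{\calI_{i,j}}. \end{displaymath}
Since $j(i + 3L,m) \leq j$, the conditioning here is finer than the one in $g(i + 3L,m)$. By (H2) and \eqref{notSpread}, each term of the sum in the lemma is therefore at most
\begin{equation}\label{term} 2/R + o(1) + 2^{C_{1} - R^{1/2}} + O_{R}\big(\Lambda\sqrt{\calI_{i,j}}\big). \end{equation}

It remains to bound $\calI_{i,j}$ on average. Fix $i$, and let $j$ run through a residue class modulo $3L$. By the chain rule, the quantities $I(\xi;W_{i,j + 3L} \mid W_{i,j})$ add up to at most $H(\xi \mid \theta_{i}) \leq 3LR$. In the same way, for fixed $j$ and for $i$ in a residue class, the quantities $I(\eta;W_{i + 3L,j} \mid W_{i,j})$ add up to at most $H(\eta \mid p_{j}) \leq 6LR$. Hence $\sum_{\calP} \calI_{i,j} \lesssim L^{2}RN$. By Cauchy--Schwarz,
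\begin{displaymath} \sum_{(i,j) \in \calP} \Lambda\sqrt{\calI_{i,j}} \lesssim_{R} N^{\kappa}LN^{3/2} = o(N^{2}). \end{displaymath}
This is the only use of the assumption $\kappa < 1/2$. Summing \eqref{term} completes the proof. \end{proof}

\subsection{Comparing horizontal scales} Lemma \ref{local} finds information in the digit $m$ at some horizontal scale $\rho^{i}$, and $i$ depends on $m$. The next lemma shows that all these contributions may be added. The reason is that any information lost in passing to a finer horizontal scale reappears as mutual information between $p$ and $\theta$.

\begin{lemma}\label{transport} There are random variables $G_{0},\ldots,G_{N - 1} \geq 0$ such that
\begin{align} \sum_{m} \E G_{m} & \leq I(p;z \mid p_{j_{0}}) + O(R^{1/2}N), \label{G1}\\ \sum_{m} \E (g(i,m) - G_{m})_{+} & \lesssim R^{1/2}N, \qquad 0 \leq i \leq N. \label{G2} \end{align}
\end{lemma}

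\begin{proof} I first show that, for $0 \leq i \leq i' \leq N$,
\begin{equation}\label{step} \sum_{m} \E (g(i,m) - g(i',m))_{+} \leq I(p;\theta_{i'} \mid \theta_{i},p_{j_{0}}) + O(N). \end{equation}
Fix $m$, write $j = j(i,m)$ and $Z = (\theta_{i'},p_{j})$, and pass through the sequence
\begin{displaymath} g(i,m), \qquad \hh([y^{i}]_{m + 1} \mid [y^{i}]_{m},Z), \qquad \hh([y^{i'}]_{m + 1} \mid [y^{i'}]_{m},Z), \qquad g(i',m). \end{displaymath}
The first difference is $\ii([y^{i}]_{m + 1};\theta_{i'} \mid [y^{i}]_{m},\theta_{i},p_{j})$. Call its expectation $I_{m}$. By (H2), its positive part has expectation at most $I_{m} + 2$.

For the second difference, note that $i + j \geq m + 1$. So \eqref{upper} shows that, given $Z$, each of $[y^{i}]_{l}$ and $[y^{i'}]_{l}$ determines the other up to $O(1)$ choices, for $l \in \{m,m + 1\}$. By the chain rule and (H3), the second difference is $O(1)$ in $L^{1}$.

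Since $j(i',m) \leq j$, the positive part of the third difference has expectation at most $2$, by (H2).

Finally, the variables
\begin{displaymath} \ldots, \quad ([y^{i}]_{m},p_{j(i,m)}), \quad ([y^{i}]_{m + 1},p_{j(i,m)}), \quad ([y^{i}]_{m + 1},p_{j(i,m + 1)}), \quad \ldots \end{displaymath}
are successively finer. They are all functions of $(p,\theta_{i})$, and they all determine $p_{j_{0}}$. The chain rule gives $\sum_{m} I_{m} \leq I(p;\theta_{i'} \mid \theta_{i},p_{j_{0}})$, and \eqref{step} follows.

Now let $M := \lceil R^{1/2} \rceil$ and $i_{l} := \lfloor lN/M \rfloor$, and define
\begin{displaymath} G_{m} := \max_{0 \leq l \leq M} g(i_{l},m). \end{displaymath}
Given $i$, apply \eqref{step} with $i'$ the least $i_{l} \geq i$. The mutual information is at most $R(i' - i) \lesssim R^{1/2}N$, which proves \eqref{G2}. For \eqref{G1}, note that
\begin{displaymath} G_{m} \leq g(N,m) + \sum_{l < M} (g(i_{l},m) - g(i_{l + 1},m))_{+}. \end{displaymath}
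Since $j(N,m) = j_{0}$, one has
\begin{displaymath} \sum_{m} \E g(N,m) \leq H([y^{N}]_{N} \mid \theta,p_{j_{0}}) \leq H(z \mid \theta,p_{j_{0}}) + 1. \end{displaymath}
By \eqref{step} and the chain rule, the remaining terms contribute at most $I(p;\theta \mid p_{j_{0}}) + O(MN)$. This proves \eqref{G1}, because
\begin{displaymath} I(p;z \mid p_{j_{0}}) = I(p;\theta \mid p_{j_{0}}) + H(z \mid \theta,p_{j_{0}}). \qedhere \end{displaymath}
\end{proof}

\subsection{Concluding the proof} Let $D$ be the random set of those $k \in \{4,\ldots,N\}$ for which
\begin{displaymath} G_{m} \geq R - 2R^{3/4}, \qquad m = k - 4, \ k - 3, \ k - 2. \end{displaymath}
Suppose that $(i,j) \in \calP \cap (A \times B)$ and $i + j \notin D$. Then some $m$ with $i + j - 4 \leq m \leq i + j - 2$ satisfies
\begin{displaymath} g(i + 3L,m) < R - R^{1/2} \quad \text{or} \quad g(i + 3L,m) - G_{m} \geq R^{3/4}. \end{displaymath}
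By Lemma \ref{local}, \eqref{G2} and Markov's inequality, the expected number of such pairs is $O(R^{-1/4}N^{2})$. Only $O(LN)$ pairs in $A \times B$ with $i + j \leq N$ lie outside $\calP$. So, with probability $1 - O(R^{-1/8})$,
\begin{displaymath} |\{(i,j) \in A \times B : i + j \leq N, \ i + j \notin D\}| \leq R^{-1/8}N^{2}, \end{displaymath}
and the conclusion of Lemma \ref{density} holds as well.

If $R$ is large enough, then on this event Lemma \ref{robust} applies to $A$, $B - j_{0}$ and $D - j_{0}$, with $n = N - j_{0}$ and with $\epsilon/2$ in place of $\epsilon$. It gives
\begin{displaymath} |\{m : G_{m} \geq R - 2R^{3/4}\}| \geq |D + \{0,1,2\}| \geq \min\{1,s + b\}(N - j_{0}) - \epsilon N/2. \end{displaymath}
Since the variables $G_{m}$ are non-negative, \eqref{G1} yields
\begin{displaymath} I(p;z \mid p_{j_{0}}) \geq \min\{1,s + b\}R(N - j_{0}) - \epsilon RN/2 - O(R^{7/8}N). \end{displaymath}
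For large $R$, this proves Proposition \ref{core}, and with it Theorems \ref{entropy} and \ref{main}. \qed

\section{Counterexamples}\label{secCounter}

This section contains the proof of Theorem \ref{counter}, and the notation starts afresh. The plan is to distort multiplication slightly, so that products fall into a set resembling the additive groups of Erd\H{o}s and Volkmann \cite{EV}. The obstacle is carrying. The $r$-th digit of a product is a sum of about $r$ terms, so it typically has size $r^{1/2}$. A distortion of size $r^{\kappa}$ leaves room for it when $\kappa > 1/2$.

\subsection{A distorted product} Let $d$ be a large integer, and put
\begin{displaymath} D := 20d + 1, \qquad \lambda := (2d + 1)^{-1/s}, \qquad s' := \frac{\log D}{\log(1/\lambda)}. \end{displaymath}
Then $s' \to s$ as $d \to \infty$. Choose $d$ so large, and $\kappa' < \kappa$ so close to $\kappa$, that the number $\nu$ defined by
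\begin{displaymath} u = s' + (1 - s')\nu/\kappa' \end{displaymath}
satisfies $\nu > 1/2$. Under the assumption of part (b), arrange that $\nu > 1$. In particular $s' < u < 1$, and $D\lambda = \lambda^{1 - s'} < 1$. Let
\begin{displaymath} E := \Big\{\sum_{l \geq 1} x_{l}\lambda^{l} : x_{l} \in \{-d,\ldots,d\}\Big\}. \end{displaymath}
This is a strongly separated self-similar set of dimension $s$. Below, $a_{m}$ and $x_{l}$ denote the digits of $a \in E$ and $\theta \in E$.

Divide the positive integers into blocks $(r_{h},r_{h + 1}]$, where $r_{0} := 0$, $r_{h + 1} := r_{h} + \ell_{h}$, and
\begin{displaymath} \ell_{h} := 1 + \left\lfloor \frac{\kappa'\log(r_{h} + 1)}{(1 - s')\log(1/\lambda)} \right\rfloor. \end{displaymath}
For $r_{h} < r \leq r_{h + 1}$, put $v_{r} := \lambda^{r_{h + 1}}D^{r_{h + 1} - r}$. Then $r^{-\kappa'}\lambda^{r} \leq v_{r} \leq \lambda^{r}$ and $v_{r + 1} \leq v_{r}/D$. Define
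\begin{displaymath} v_{m,l} := \max\{v_{m + l},m^{-\kappa}\lambda^{m + l}\} \quad \text{and} \quad \phi(a,\theta) := \sum_{m,l \geq 1} a_{m}x_{l}v_{m,l}. \end{displaymath}
Increasing either index by one divides $v_{m,l}$ by at least $D$. Moreover,
\begin{equation}\label{agree} v_{m,l} = v_{m + l} \quad \text{whenever } m \geq (m + l)^{\kappa'/\kappa}. \end{equation}

Suppose that the digits of $a,a' \in E$ first differ at position $m$, and those of $\theta,\theta' \in E$ at position $l$. Since $2d/(D - 1) = 1/10$, the series for $a - a'$ and $\theta - \theta'$ differ from their first non-zero terms by a relative error of at most $0.1$. For the mixed difference of $\phi$, the relative error is at most $1.1^{2} - 1$. Hence
\begin{equation}\label{twist} \frac{m^{-\kappa}}{2} \leq \frac{\phi(a,\theta) - \phi(a,\theta') - \phi(a',\theta) + \phi(a',\theta')}{(a - a')(\theta - \theta')} \leq 2. \end{equation}
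Extend each function $\phi(a,\cdot)$ to the convex hull of $E$, affinely on the gaps. Then \eqref{twist} remains true for all distinct $\theta,\theta'$ in the hull.

\subsection{The family} Let $M_{h} := \lceil r_{h + 1}^{\nu}D^{\ell_{h}} \rceil$. By the choice of $\ell_{h}$ and $\nu$,
\begin{displaymath} M_{h} = \lambda^{-(u + o(1))\ell_{h}}, \qquad h \to \infty. \end{displaymath}
So there is $h_{0} \geq 1$ such that $M_{h} \leq \lambda^{-\ell_{h}}/2$ for $h \geq h_{0}$. The Cantor set
\begin{displaymath} G := \Big\{\sum_{h \geq h_{0}} n_{h}\lambda^{r_{h + 1}} : n_{h} \in \{0,\ldots,M_{h} - 1\}\Big\} \end{displaymath}
has Hausdorff dimension $u$, by the mass distribution principle and $\ell_{h} = o(r_{h})$. Define
\begin{displaymath} X := E \times G \quad \text{and} \quad \pi_{\theta}(a,b) := b + \phi(a,\theta). \end{displaymath}
Then $\Hd X \geq s + u$. I ignore the translation of $X$, and the affine change of $\theta$, which are needed to match the normalisations of the introduction.

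Since $\phi(0,\theta) = \phi(a,0) = 0$, the upper bound in \eqref{twist} shows that the curves are uniformly Lipschitz. It also gives $|\phi(a,\theta) - \phi(a',\theta)| \leq 2|a - a'|$, and the upper bound in Definition \ref{defT}. For the lower bound, let $p = (a,b)$ and $q = (a',b')$. If $|b - b'| \geq 4|a - a'|$, then $|\Delta_{pq}(\theta)| \gtrsim |p - q|$. Otherwise $|a - a'| \sim |p - q|$, so $m \lesssim \log(4/|p - q|)$ in \eqref{twist}. In both cases the lower bound holds, and the family is $\kappa$-transversal.

\subsection{Counting the values} Write $c_{r}(a,\theta) := \sum_{m + l = r} a_{m}x_{l}$. For $T \in \N$, let $F_{T}$ be the set of points $(\theta,\pi_{\theta}(a,b))$ with $\theta \in E$, $(a,b) \in X$, and
\begin{equation}\label{carry} |c_{r}(a,\theta)| \leq Tr^{\nu} \quad \text{for all } r. \end{equation}
For such a point,
\begin{displaymath} \pi_{\theta}(a,b) = \Big(b + \sum_{r} c_{r}v_{r}\Big) + \sum_{m,l} a_{m}x_{l}(v_{m,l} - v_{m + l}). \end{displaymath}
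The term in brackets has the form $\sum_{h \geq 0} n_{h}\lambda^{r_{h + 1}}$, with integers $|n_{h}| \leq (T + 1)M_{h}$. Up to an error of $O(T\lambda^{r_{h}})$, it therefore takes at most
\begin{displaymath} \prod_{h' < h} (2T + 3)M_{h'} = \lambda^{-(u + o(1))r_{h}} \end{displaymath}
values. Here I used that $h = o(r_{h})$.

By \eqref{agree}, the last sum is determined, up to an error of $O(r_{h}\lambda^{r_{h}})$, by the first $r_{h}$ digits of $\theta$ and the first $r_{h}^{\kappa'/\kappa} = o(r_{h})$ digits of $a$. There are $\lambda^{-sr_{h}}$ choices for these digits of $\theta$, and $\lambda^{-o(r_{h})}$ choices for these digits of $a$. Since $r_{h + 1}/r_{h} \to 1$, it follows that $\Bd F_{T} \leq s + u$, and that every vertical section of $F_{T}$ has upper box dimension at most $u$.

To prove (a), let $F := \bigcup_{T} F_{T}$. Then $\Pd F \leq s + u$. Fix $(a,b) \in X$, and choose the digits of $\theta$ independently and uniformly. Then $c_{r}$ is a sum of fewer than $r$ independent variables, each with mean zero and bounded by $d^{2}$. By Hoeffding's inequality,
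\begin{displaymath} \PP(|c_{r}| > r^{\nu}) \leq 2\exp(-r^{2\nu - 1}/(2d^{4})), \end{displaymath}
which is summable because $\nu > 1/2$. By the Borel--Cantelli lemma, \eqref{carry} holds for some $T$, for almost every $\theta$. These $\theta$ form a set of dimension $s$, so $\Hd (F \cap \Gamma_{(a,b)}) \geq s$.

In part (b), $\nu > 1$, so \eqref{carry} holds with $T = d^{2}$ for all $a,\theta \in E$. Thus, for each $\theta \in E$, the set $\pi_{\theta}(X)$ is a vertical section of $F_{d^{2}}$, and $\Bd \pi_{\theta}(X) \leq u$. This completes the proof of Theorem \ref{counter}. \qed

\begin{thebibliography}{99}

\bibitem{Bo1} J. Bourgain, \emph{On the Erd\H{o}s--Volkmann and Katz--Tao ring conjectures}, Geom. Funct. Anal. \textbf{13} (2003), 334--365.

\bibitem{Bo} J. Bourgain, \emph{The discretized sum-product and projection theorems}, J. Anal. Math. \textbf{112} (2010), 193--236.

\bibitem{CPZ} A. Cohen, C. Pohoata and D. Zakharov, \emph{Lower bounds for incidences}, Invent. Math. \textbf{240} (2025).

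\bibitem{CSWZ} A. Cohen, P. Shmerkin, H. Wang and D. Zakharov, \emph{Spread-out Furstenberg sets II: general configurations and fractal restricted projections}, arXiv:2610.13682.

\bibitem{EM} G. A. Edgar and C. Miller, \emph{Borel subrings of the reals}, Proc. Amer. Math. Soc. \textbf{131} (2003), 1121--1129.

\bibitem{EK} M. Einsiedler and A. Katok, \emph{Invariant measures on $G/\Gamma$ for split simple Lie groups}, Comm. Pure Appl. Math. \textbf{56} (2003), 1184--1221.

\bibitem{EV} P. Erd\H{o}s and B. Volkmann, \emph{Additive Gruppen mit vorgegebener Hausdorffscher Dimension}, J. Reine Angew. Math. \textbf{221} (1966), 203--208.

\bibitem{Fa} K. J. Falconer, \emph{Hausdorff dimension and the exceptional set of projections}, Mathematika \textbf{29} (1982), 109--115.

\bibitem{FO} K. F\"assler and T. Orponen, \emph{On restricted families of projections in $\R^{3}$}, Proc. London Math. Soc. \textbf{109} (2014), 353--381.

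\bibitem{Gr} B. Green, \emph{A Szemer\'edi-type regularity lemma in abelian groups, with applications}, Geom. Funct. Anal. \textbf{15} (2005), 340--376.

\bibitem{HR} H. Halberstam and K. F. Roth, \emph{Sequences}, second edition, Springer, 1983.

\bibitem{Ho} M. Hochman, \emph{On self-similar sets with overlaps and inverse theorems for entropy}, Ann. of Math. \textbf{180} (2014), 773--822.

\bibitem{Ka} R. Kaufman, \emph{On Hausdorff dimension of projections}, Mathematika \textbf{15} (1968), 153--155.

\bibitem{Mann} H. B. Mann, \emph{A proof of the fundamental theorem on the density of sums of sets of positive integers}, Ann. of Math. \textbf{43} (1942), 523--527.

\bibitem{Ob} D. M. Oberlin, \emph{Restricted Radon transforms and projections of planar sets}, Canad. Math. Bull. \textbf{55} (2012), 815--820.

\bibitem{O} T. Orponen, \emph{Improving Kaufman's exceptional set estimate for packing dimension}, arXiv preprint, October 2016.

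\bibitem{OPY} T. Orponen, A. Py\"or\"al\"a and G. Yi, \emph{Furstenberg set theorem for transversal families of functions}, arXiv:2508.19047.

\bibitem{OS1} T. Orponen and P. Shmerkin, \emph{On the Hausdorff dimension of Furstenberg sets and orthogonal projections in the plane}, Duke Math. J. \textbf{172} (2023), 3559--3632.

\bibitem{OS2} T. Orponen and P. Shmerkin, \emph{Projections, Furstenberg sets, and the $ABC$ sum-product problem}, arXiv:2301.10199.

\bibitem{OS3} T. Orponen and P. Shmerkin, \emph{Spread-out Furstenberg sets I: the sticky case}, arXiv:2610.13677.

\bibitem{PS} Y. Peres and W. Schlag, \emph{Smoothness of projections, Bernoulli convolutions, and the dimension of exceptions}, Duke Math. J. \textbf{102} (2000), 193--251.

\bibitem{RW} K. Ren and H. Wang, \emph{Furstenberg sets estimate in the plane}, arXiv:2308.08819.

\bibitem{Sz} L. A. Sz\'ekely, \emph{Crossing numbers and hard Erd\H{o}s problems in discrete geometry}, Combin. Probab. Comput. \textbf{6} (1997), 353--358.

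\bibitem{Wo} T. Wolff, \emph{Recent work connected with the Kakeya problem}, Prospects in Mathematics (Princeton, NJ, 1996), Amer. Math. Soc., 1999, 129--162.

\end{thebibliography}

\end{document}
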